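\documentclass[a4paper,11pt,DIV=13,parskip=half-,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathcal{R}}
\newcommand{\vf}{\mathcal{V}}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Nonorientable free boundary minimal surfaces in mean convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every strictly mean convex domain in $\R^3$ other than a ball contains infinitely many geometrically distinct, nonorientable, embedded free boundary minimal surfaces. No symmetry is assumed, and the existence result extends to Riemannian three-manifolds. We also prove that the topology of these surfaces cannot be prescribed: there are strictly mean convex solid tori in $\R^3$ without any embedded free boundary minimal Möbius band.
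\end{abstract}

\section{Introduction}

Which compact Riemannian three-manifolds $M$ contain a nonorientable free boundary minimal surface? By this we always mean a compact, properly embedded surface $S$ with zero mean curvature which meets $\partial M$ orthogonally. Such a surface is dual to a class in $H^1(M;\Z_2)$, and it is one-sided precisely if that class restricts nontrivially to $S$. If $M$ is orientable, then one-sided and nonorientable are synonymous. Hence $H^1(M;\Z_2)\neq0$ is a necessary condition. In the Euclidean ball, where it fails, all orientable types are realised \cite{KKMS}. Schulz \cite{Schulz} constructed infinitely many free boundary minimal Möbius bands in every strictly mean convex round toroid. His proof relies on dihedral symmetry, on explicit helicoidal sweepouts and on a classification of the minimal discs in the toroid.

In the absence of symmetry, min-max theory provides infinitely many minimal surfaces \cite{MN,IMN,Song}, also with free boundary \cite{ZWang}. For generic metrics on closed manifolds, the null-homologous min-max surfaces are two-sided \cite{CM,Zhou}. Min-max theory in nonzero homology classes has been developed in \cite{TWang,LW}. However, a nonzero class need not force one-sidedness. In a solid torus, for instance, it is represented by a meridian disc together with any collection of separating surfaces. The goal of this article is to show that the topological obstruction is nevertheless the only one.

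\begin{theorem}\label{thm:main}
Let $(M,g)$ be a compact, connected Riemannian three-manifold whose boundary is strictly mean convex or empty, and let $0\neq\alpha\in H^1(M;\Z_2)$. Then $M$ contains infinitely many connected, embedded free boundary minimal surfaces $S$ with the following properties.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $S$ is one-sided. In particular, $S$ is nonorientable if $M$ is orientable.
\item $S$ is dual to $\alpha$.
\item $\partial S\neq\emptyset$ unless $\partial M=\emptyset$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:euclid}
A smooth, compact, strictly mean convex domain $M\subset\R^3$ contains a nonorientable, embedded free boundary minimal surface if and only if it is not diffeomorphic to a ball. In that case it contains infinitely many, no two of which are related by a symmetry of $M$.
\end{corollary}

To our knowledge, even the existence of one such surface was unknown for a general mean convex solid torus, or for a general metric on the three-torus. In view of \cite{Schulz} one might hope to find Möbius bands among these surfaces. Our second result shows that this is impossible in general.

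\begin{theorem}\label{thm:non}
For every $b\in\N$ there exists a strictly mean convex solid torus $M\subset\R^3$ in which every connected, embedded free boundary minimal surface with first Betti number at most $b$ is disjoint from some meridian disc. In particular, every such surface is orientable, and $M$ contains neither a free boundary minimal Möbius band nor a free boundary minimal annulus winding around $M$.
\end{theorem}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}, using the Allen--Cahn energy for sections of a line bundle (cf.~\cite{BO,GL}). Sweepouts of energy $A$ can have about $A^3$ essential parameters (Section~\ref{sec:sweep}). On the other hand, a minimal surface in the class $\alpha$ which is disconnected or two-sided does not cross some stable minimal surface. It therefore leaves a \emph{wall} of definite size uncovered. The key observations, proved in Section~\ref{sec:width}, are that walls persist for all time under the Allen--Cahn flow, and that a family of sections with walls has only $O(A)$ essential parameters. This linear bound is inspired by Song's cylindrical Weyl law \cite{Song}. The boundary regularity theory for the Allen--Cahn equation is still under development \cite{LPS}. We avoid it by working in smoothings of the double of $M$ (Section~\ref{sec:compact}).

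Theorem~\ref{thm:non} is proved independently in Section~\ref{sec:non}. The solid torus is a generic convex body with a thin handle, and the main step is an area estimate which requires no information about the surface inside the handle.

\section{Construction of twisted sweepouts}\label{sec:sweep}

\paragraph{Doubling.}
We fix $(M,g)$ and $\alpha$ as in Theorem~\ref{thm:main}. For $\lambda\in[0,1]$ let $g_\lambda=(1+\lambda\vartheta)g$, where $\vartheta\colon M\to[0,1]$ is a smooth function supported in the interior, to be chosen in Section~\ref{sec:proof}. Let $N$ be the double of $M$ and $\tau$ the reflection across the \emph{mirror} $\partial M\subset N$. If $\partial M=\emptyset$, we set $N=M$ and $\tau=\mathrm{id}$, and all statements about the mirror are void. Areas are measured in $N$, and $\hat S$ denotes $S\cup\tau S$.

Near the mirror the doubled metric is $dr^2+h_{|r|}$ in Fermi coordinates, which we use to define the smooth structure. Let $\varrho$ be smooth, even and convex with $\varrho''(0)>0$ and $\varrho(r)=|r|$ for $|r|\geq1$. For large $k\in\N$ we replace $h_{|r|}$ by $h_{\varrho(kr)/k}$. By \cite[Theorem~2.1]{White17}, a generic $\tau$-invariant metric is \emph{bumpy}: no closed, immersed minimal surface has a nontrivial Jacobi field. We add a perturbation of $C^2$-norm at most $1/k$ to achieve this. After pulling back by an equivariant diffeomorphism close to the identity, we may assume that $r$ is still the signed distance from the mirror.

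We call the resulting metrics $g_{\lambda,k}$ \emph{smoothings}. They are uniformly Lipschitz in a fixed atlas and converge uniformly to $g_\lambda$. Their curvature is $O(k)$ on $\{|r|\leq1/k\}$ and uniformly bounded elsewhere. Since the metric of the level sets is even in $r$, strict mean convexity provides $c>0$ such that for large $k$
\begin{equation}\label{eq:convex}
\tr_\Pi\nabla^2r\leq-c\min\{1,kr\}
\end{equation}
whenever $0<r<c$ and the plane $\Pi$ makes an angle less than $c$ with the level set of $r$.

\paragraph{Phase transitions.}
Let $L\to N$ be the pullback of the flat real line bundle over $M$ with first Stiefel--Whitney class $\alpha$. Let $X$ be the Hilbert space of $\tau$-invariant $H^2$-sections of $L$. Its elements are continuous, and locally they are functions defined up to sign. With $W(u)=\frac14(1-u^2)^2$ and $\sigma=\frac23\sqrt2$ we set
\[
e(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad
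E_\eps(u)=\frac1\sigma\int_Ne(u),\qquad
\res(u)=\Delta u-\frac{W'(u)}{\eps^2}.
\]
The Krasnoselskii genus $\gen(Y)$ of a compact, symmetric subset $Y$ of a sphere is the least $n$ for which there is a continuous, odd map $Y\to\R^n\setminus\{0\}$. We recall that $\gen(S^p)=p+1$, that $\gen(\emptyset)=0$, and that
\begin{equation}\label{eq:BU}
\gen\bigl(F^{-1}(0)\bigr)\geq\gen(Y)-n\quad\text{ for every continuous, odd map }F\colon Y\to\R^n.
\end{equation}
We fix $p\in\N$. A \emph{sweepout} is a continuous, odd map $f\colon Y\to X\cap\{|u|<1\}$, where $Y\subset S^p$ is compact and symmetric. Let $\gamma(A)$ be the largest integer $j$ such that, for all sufficiently small $\eps$, there is a sweepout with $\gen(Y)\geq j$ and $E_\eps\circ f<A$. We write $\gamma_\lambda$ or $\gamma_{\lambda,k}$ to indicate the metric. The following construction is a variant of those in \cite{Guth,GG}.

\begin{lemma}[Sweepout construction]\label{lem:sweep}
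There is $C_1$ such that $\gamma_\lambda(C_1p^{1/3})=p+1$ for all $p$ and $\lambda$.
\end{lemma}

\begin{proof}
Let $h=p^{-1/3}$. We triangulate $M$ by at most $Ch^{-3}$ simplices, each $C$-bi-Lipschitz to a regular simplex of side $h$. On the interior of the $i$-th simplex we trivialise $L$ and choose a Euclidean coordinate $z$ with values in $[3i,3i+1]$. Given a real polynomial $P\neq0$ of degree at most $p$ with set of complex zeros $Z_P$, let
\[
u_P=\operatorname{sign}P(z)\,\min\bigl\{1,\eps^{-1}\dist(z,Z_P)\bigr\}\,\min\bigl\{1,\eps^{-1}\dist(\,\cdot\,,\text{2-skeleton})\bigr\}.
\]
This section is $C/\eps$-Lipschitz. It is odd in $P$ and depends continuously on $P$ in $C^0$. Each zero of $P$ affects at most one simplex, so $\{|u_P|<1\}$ has volume at most $C\eps(h^{-1}+ph^2)$. Extending $u_P$ evenly to $N$, we obtain $E_\eps(u_P)\leq Cp^{1/3}$. We now let $P$ range over the unit sphere $S^p$, apply the heat semigroup of a smooth invariant metric for a short time, and multiply by a constant slightly less than $1$. This yields a sweepout with a comparable energy bound.
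\end{proof}

We use the following local result of Hutchinson--Tonegawa \cite{HT}, Tonegawa--Wickramasekera \cite{TW} and Guaraco \cite{Guaraco}.

\begin{theorem}\label{thm:reg}
Let $\eps_j\to0$ and let $u_j$ solve $\res(u_j)=0$ in a Riemannian three-ball, with $|u_j|\leq1$ and with bounded energies and Morse indices. Along a subsequence, $\sigma^{-1}e(u_j)$ converges to the area measure of a smooth, embedded minimal surface $\Sigma$ with locally constant integer multiplicity, and $|u_j|\to1$ locally uniformly away from $\Sigma$. Moreover, $\Sigma$ is stable in every open set in which the $u_j$ are stable.
\end{theorem}

A \emph{test region} is a set $O\cup\tau O$, where $O$ is a small ball or spherical shell which is either $\tau$-invariant or disjoint from $\tau O$. A minimal surface is \emph{$p$-stable} if it is stable in at least one of any $p+1$ disjoint test regions.

Let $u_j\in X$ be critical points for a fixed smoothing, with $|u_j|\leq1$, bounded energy and Morse index at most $p$ in $X$. In an invariant ball the odd index is at most the even index, so Theorem~\ref{thm:reg} applies near every point. If $u_j$ is unstable in a test region, then the first Dirichlet eigenfunction gives a negative direction in $X$. Hence the limit is a closed, invariant, $p$-stable minimal surface $\Sigma$.

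The bundle $L$ is nontrivial, and $u_j$ trivialises it outside a tubular neighbourhood of $\Sigma$. Thus $\Sigma\neq\emptyset$, and by the Thom isomorphism $\Sigma$ is dual to $w_1(L)$ if it is connected. We call a closed, embedded minimal surface \emph{admissible} if it is invariant, $p$-stable, connected, dual to $w_1(L)$ and one-sided.

\section{Compactness under doubling}\label{sec:compact}

\begin{lemma}\label{lem:graph}
There is $c>0$ such that the following holds for all smoothings. If an embedded minimal surface $\Sigma$ is stable in a ball of radius $\rho\leq c$ around $x\in\Sigma$, then $\Sigma$ contains, in a chart of the fixed atlas, a graph of slope at most $1$ over the disc of radius $c\rho$ in $T_x\Sigma$.
\end{lemma}

\begin{proof}
Minimal graphs of bounded slope solve a uniformly elliptic equation in two variables with bounded right-hand side. They therefore satisfy uniform interior $C^{1,\beta}$ and $W^{2,q}$ estimates. If the lemma fails, the usual point selection and a rescaling by factors $1/\ell\to\infty$ produce a complete, nonflat minimal surface $\Sigma_\infty$ in $\R^3$. The convergence is in $C^1$ and weakly in $W^{2,q}$.

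The rescaled metrics have curvature $O(\ell^2+\ell/w)$ in a layer of width $w=2/(k\ell)$ around the mirror, and $O(\ell^2)$ elsewhere. If $w$ stays away from $0$, or if the layer escapes to infinity, then the curvature tends to zero locally uniformly. Otherwise the layer converges to a plane, which $\Sigma_\infty$ meets transversally outside a discrete set. On compact sets avoiding this discrete set, the layer cuts out area $O(w)$, so that $\int|\Ric|\to0$.

In either case $\int|A|^2\zeta^2\leq\int|\nabla\zeta|^2$ holds on $\Sigma_\infty$ for all test functions supported away from a discrete set. By a logarithmic cutoff it holds for all test functions. Then $\Sigma_\infty$ is flat by \cite{FS}, a contradiction.
\end{proof}

Let $\mathcal S_\lambda$ be the set of surfaces in $(M,g_\lambda)$ with the properties stated in Theorem~\ref{thm:main}. We recall the removable singularity theorems \cite[Proposition~1]{CS} and \cite[Theorem~4.1]{FL}: a properly embedded minimal surface of finite topology in a punctured ball, or a free boundary one in a punctured half-ball, extends smoothly across the puncture. If $\partial M$ is strictly mean convex, the extension cannot touch $\partial M$ at an interior point.

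\begin{lemma}\label{lem:compact}
Let $\lambda_k\to\lambda$ and let $\Sigma_k\subset(N,g_{\lambda_k,k})$ be admissible surfaces of bounded area, for a sequence $k\to\infty$. Then a subsequence converges in Hausdorff distance to $\hat S$ for some $S\in\mathcal S_\lambda$, and the areas converge to a positive integer multiple of $|\hat S|$.
\end{lemma}

\begin{proof}
By $p$-stability we may pass to a subsequence which is stable near every point outside a finite set $\mathcal P$. Moreover, every $x\in\mathcal P$ has a neighbourhood in which each shell centred at $x$ is a region of stability for infinitely many $k$; otherwise we would find $p+1$ disjoint unstable shells. By Lemma~\ref{lem:graph}, a subsequence converges in $C^1$ with finite multiplicity away from $\mathcal P$. The monotonicity formula holds uniformly for uniformly Lipschitz metrics. It gives Hausdorff convergence and excludes concentration of area at $\mathcal P$.

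Being one-sided, $\Sigma_k$ is not a component of the mirror. Hence a local sheet of $\Sigma_k$ which meets the mirror is invariant and orthogonal to it. Such sheets converge to doubles of $C^{1,\beta}$, and hence smooth, free boundary minimal graphs.

Suppose that sheets contained in $\{r>0\}$ converge to a sheet touching the mirror. Near the touching point, \eqref{eq:convex} gives $\Delta r\leq-c\min\{1,kr\}$ on the approximating sheets. The limit of $r$ is then nonnegative and superharmonic with a zero, so it vanishes identically. Consequently $\Delta r\leq-\Lambda_kr$ with $\Lambda_k\to\infty$ on discs of fixed size. This is impossible for a positive function.

By the maximum principle and the Hopf lemma, the limit in $M\setminus\mathcal P$ is thus a properly embedded free boundary minimal surface $S$. Near $x\in\mathcal P$ it is graphical at scale $\dist(\cdot,x)$. The tangent cones of $\hat S$ at $x$ are therefore smooth and embedded away from the vertex, so they are planes. Hence $\dist(\cdot,x)$ has no critical points on $S$ near $x$. It follows that $S$ has finite topology there and extends across $x$.

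Since $\Sigma_k$ is connected and invariant, $S$ is connected and meets $\partial M$ if $\partial M\neq\emptyset$. For large $k$, the surface $\Sigma_k\cap M$ lies in a tubular neighbourhood $\mathcal N$ of $S$. The class $\alpha$ vanishes on $M\setminus\mathcal N$, so $S$ is dual to $\alpha$. It does not vanish on $\mathcal N$, so $S$ is one-sided.
\end{proof}

Given a smoothing and $A>0$, let $\mathcal D$ be the set of closed, connected, embedded minimal surfaces in $N$ with area at most $2A$ and stable two-sided cover. By compactness and bumpiness, $\mathcal D$ is finite and these covers are strictly stable.

\begin{lemma}\label{lem:stable}
Let $\Sigma\subset N$ be a closed, embedded minimal surface of area at most $A$ which is disconnected, or two-sided and nonseparating. Then some $D\in\mathcal D$ is contained in $\Sigma$ or disjoint from $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that no component of $\Sigma$ has stable two-sided cover. The metric completion of some component of $N\setminus\Sigma$ has at least two boundary components, and all of them are unstable. Pushing them inwards along their first eigenfunctions makes the boundary strictly mean convex. We then minimise area in the nonzero homology class of one boundary component, and let $D$ be a component of the minimiser.
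\end{proof}

\section{Width estimate}\label{sec:width}

\paragraph{Walls.}
By Lemma~\ref{lem:graph} we can fix finitely many embedded boxes $\B^2\times[-1,1]$ in $N$, independent of $\lambda$, $k$ and $A$, such that every $D\in\mathcal D$ crosses one of them as a graph over $\B^2$ with values in $(-\frac12,\frac12)$. We say that $u\in X$ \emph{has a wall} if, in one of the boxes, $|u|>\frac12$ along the graph of some continuous function $f\colon\B^2\to(-1,1)$.

\begin{lemma}\label{lem:wall}
There is $C_0$, independent of $\lambda,k,\eps$, with the following property. For every $A>0$ there is a continuous, odd map $F\colon X\to\R^n$ with $n\leq C_0(A+1)$ such that $F(u)\neq0$ whenever $u$ has a wall and $E_\eps(u)\leq A$.
\end{lemma}

\begin{proof}
It suffices to treat one box, over which we trivialise $L$. For $z\in(-1,1)$ let
\[
w_u^\pm(z)=\sup_{f(0)=z}\ \min_{y\in\B^2}\ \pm u\bigl(y,f(y)\bigr),\qquad
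\psi_u=(w_u^+-\tfrac12)_+-(w_u^--\tfrac12)_+ .
\]
The functions $w_u^\pm$ are lower semicontinuous in $z$ and $1$-Lipschitz in $u\in C^0$. The open sets $\{w_u^\pm>\frac12\}$ are disjoint, and at least one is nonempty if $u$ has a wall in this box.

Suppose that $\psi_u$ has alternating signs at $z_0<\dots<z_m$, with corresponding functions $f_0,\dots,f_m$. Consecutive graphs are disjoint because $u$ has opposite signs on them. Hence $f_0<\dots<f_m$ on all of $\B^2$. On every vertical segment, $u$ therefore passes $m$ times between $-\frac12$ and $\frac12$. Since $e(u)\geq\sqrt{2W(u)}\,|\nabla u|$, Fubini's theorem gives $m\leq CA$.

Thus some nonzero polynomial of degree at most $CA$ has the same sign as $\psi_u$ wherever $\psi_u\neq0$. We may take $F(u)=\bigl(\int_{-1}^1z^i\psi_u\,dz\bigr)_{0\leq i\leq CA}$.
\end{proof}

\paragraph{Collars.}
For the rest of this section we fix a smoothing and $A>0$. Given $D\in\mathcal D$, let $\tilde D$ be a component of its unit normal bundle. Let $\omega>0$ and $\varphi>0$ be the first eigenvalue and eigenfunction of its stability operator. We equip $U=\tilde D\times(-s_0,s_0)$ with the metric pulled back by $(y,s)\mapsto\exp(s\varphi(y)\nu(y))$. For small $s_0$ this map embeds $\{s>0\}$ in $N$, and the mean curvature vector of the level sets of $s$ satisfies
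\begin{equation}\label{eq:speed}
ds(\vec H)=-\omega s+O(s^2).
\end{equation}
We may assume that $ds(\vec H)<0$ for $s>0$, and that every level set with $s>0$ contains a graph in one of the boxes.

\begin{lemma}\label{lem:gap}
Given $\theta>0$ there is $s_*>0$ with the following property. Let $\vf$ be a stationary varifold in $U$ of mass at most $A+1$, supported in $\{s\geq0\}$, with density at least $\theta$ at every point of its support. Then its support is disjoint from $\{0<s\leq s_*\}$.
\end{lemma}

\begin{proof}
We first show that the support of $\vf'=\vf\llcorner\{s>0\}$ does not meet $\{s=0\}$. Let $d$ be the signed distance from this minimal surface. Then $|\dv_\vf\nabla d|\leq C(d+|\nabla^\vf d|^2)$. Testing with $(\eta-d)_+\nabla d$ gives $\int_{\{d<\eta\}}|\nabla^\vf d|^2\leq C\eta^2$ for small $\eta$. In particular the planes of $\vf-\vf'$ are tangent to $\{s=0\}$, so $\vf-\vf'$ is stationary for normal variations. Next we test $\vf$ with $(1-d/\eta)_+Z$, where $Z\perp\nabla d$. The term containing the derivative of the cutoff is at most
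\[
\frac C\eta\int_{\{0<d<\eta\}}|\nabla^\vf d|\leq C\|\vf\|(\{0<d<\eta\})^{1/2}\to0\quad\text{ as }\eta\to0.
\]
Hence $\vf-\vf'$ is stationary, and so is $\vf'$. If the support of $\vf'$ meets $\{s=0\}$, then it contains $\{s=0\}$ by the strong maximum principle \cite{SW}. By upper semicontinuity, $\vf'$ then has density at least $\theta$ on $\{s=0\}$. This is absurd since $\|\vf'\|(\{s=0\})=0$.

Now suppose that varifolds $\vf_i$ as in the statement have support points with $0<s\to0$. A subsequence converges to a varifold of the same kind, and the supports converge locally in Hausdorff distance. By the first step, the support of $\vf_i$ misses some level $\{s=\rho\}$ for large $i$. Below that level, $s$ attains a positive maximum on the support. This contradicts $ds(\vec H)<0$ and the maximum principle \cite[Theorem~1]{White10}.
\end{proof}

Let $\xi(u)=\frac\eps2|\nabla u|^2-\frac1\eps W(u)$. The next lemma follows the arguments of \cite{HT,RS}; we include the short proof in the form that we need.

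\begin{lemma}\label{lem:almost}
There is $\theta\in(0,1)$ with the following property. Let $\eps_j\to0$ and let $u_j\colon U\to[-1,1]$ be smooth with bounded energy, $\sup\xi(u_j)_+\to0$ and $\int\eps_j\res(u_j)^2\to0$. Then a subsequence of the measures $\mu_j=e(u_j)\,d\mathrm{vol}$ converges to the weight $\mu$ of a stationary varifold with density at least $\theta$ on its support. On every compact set disjoint from that support, $|u_j|>\frac34$ for large $j$.
\end{lemma}

\begin{proof}
We omit the index $j$ in integrands. For every compactly supported vector field $Z$,
\begin{equation}\label{eq:stress}
\int e\dv Z-\eps\langle\nabla_{\nabla u}Z,\nabla u\rangle=\int\eps\res\,\langle Z,\nabla u\rangle .
\end{equation}
Let $d=\dist(\cdot,x)$ and $0<\rho<R$ with $R$ small. We take $Z=\psi\,d\nabla d$, where $\psi=(\max\{d,\rho\}^{-2}-R^{-2})_+$. On $B_R$ the integrand on the left equals
\[
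2\rho^{-2}e\,1_{B_\rho}-2R^{-2}e+2\eps d^{-2}(\partial_du)^2\,1_{B_R\setminus B_\rho}-\psi\xi+O(e).
\]
The integrand on the right is at most $\rho^{-2}e\,1_{B_\rho}+2\eps d^{-2}(\partial_du)^2\,1_{B_R\setminus B_\rho}+\eps\res^2$. Since $\int\psi\leq CR$, we obtain, uniformly in $\rho$ and $x$,
\begin{equation}\label{eq:mono}
\rho^{-2}\mu_j(B_\rho)+\int\psi|\xi|\leq CR^{-2}\mu_j(B_R)+o(1).
\end{equation}
The bound on $\xi$ implies $\eps|\nabla u|\leq1$. Thus $|u_j(x_j)|\leq\frac34$ implies $\mu_j(B_{\eps_j}(x_j))\geq c\eps_j^2$. By \eqref{eq:mono}, $\mu(B_R(x))\geq\theta\pi R^2$ at every limit $x$ of such points. Near any other point we may assume $u_j>\frac34$. Multiplying $\res$ by $\eps\zeta^2(1-u)$ for a cutoff $\zeta$ and integrating by parts then shows that $\mu$ vanishes there.

Let $\nu\leq\mu$ be a limit of the measures $|\xi(u_j)|\,d\mathrm{vol}$. By \eqref{eq:mono}, the function $d^{-2}$ is locally $\nu$-integrable for every $x$. In view of the lower density bound, this forces $d\nu/d\mu=0$ almost everywhere, so $\nu=0$. By \eqref{eq:stress}, the varifolds with weight $\mu_j$ and planes $(\nabla u_j)^\perp$ converge to a stationary varifold.
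\end{proof}

\paragraph{Persistence of walls.}
The Allen--Cahn flow $\partial_tu=\res(u)$ defines an odd semiflow $\Phi_t$ on $X$. It decreases $E_\eps$ and preserves the condition $|u|<1$. A wall near $D$ is squeezed by the flow and eventually collapses. We show that a new wall opens before this happens.

\begin{lemma}\label{lem:persist}
Every $D\in\mathcal D$ has a slab $G_D=\{s_1\leq s\leq6s_1\}$ with the following properties.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item Every closed, embedded minimal surface of area at most $A$ which contains $D$ or is disjoint from $D$ is disjoint from $G_D$.
\item Let $\eps$ be sufficiently small. If $|u_0|<1$ and $E_\eps(u_0)\leq A$, and if $|u_0|>\frac34$ on $G_D$, then $u(t)=\Phi_t(u_0)$ has a wall for every $t\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $0<6s_1<s_*$, with $s_*$ from Lemma~\ref{lem:gap} and $\theta$ from Lemma~\ref{lem:almost}. This gives (i). For (ii) we trivialise $L$ over $\{s>0\}$ so that $u_0>\frac34$ on $G_D$.

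\emph{Step 1: bounded times.} Let
\[
s_-(t)=s_1e^{-\omega t}(3-e^{-\omega t}),\qquad s_+(t)=s_1e^{-\omega t}(4+e^{-\omega t}),
\]
so that $\dot s_\pm+\omega s_\pm=\mp\omega s_1e^{-2\omega t}$. If $s_1$ is small, \eqref{eq:speed} shows that both boundary components of $\Omega_t=\{s_-\leq s\leq s_+\}$ move inwards strictly faster than by mean curvature. The slab $\Omega'_t=\{3s_1\leq se^{\omega t}\leq4s_1\}$ lies in the interior of $\Omega_t$.

Fix $T$. Let $d$ be a smooth truncation of the signed distance from $\partial\Omega_t$, positive inside and locally constant outside a thin neighbourhood of $\partial\Omega_t$. For some $d_0>0$ we then have $|\nabla d|=1$ and $\partial_td\leq\Delta d$ on $\{|d|\leq d_0\}$ for $t\leq T$. We may assume $d>d_0$ on $\Omega_t'$, and $d<-d_0$ near the ends of the collar and, initially, outside $G_D$. Following \cite{FM}, let $q(z)=\tanh(z/\sqrt2)$ and
\[
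v=q\Bigl(\frac{d-\zeta}\eps\Bigr)-\delta,\qquad
\delta(t)=\tfrac14e^{-t/\eps^2}+\eps^2,\qquad
\zeta(t)=\frac5\eps\int_0^t\delta .
\]
Note that $\zeta\leq5\eps(1+T)$. Since $q''=W'(q)$, and $W'(q-\delta)-W'(q)\leq-\delta(1-5q')$ for $0\leq\delta\leq\frac13$, we have
\[
\partial_tv-\res(v)\leq\eps^{-1}q'\,(\partial_td-\Delta d)+\eps^{-2}q''\,(1-|\nabla d|^2)-1 .
\]
The first two terms are nonpositive on $\{|d|\leq d_0\}$ and exponentially small elsewhere. So $v$ is a subsolution for small $\eps$. Moreover $v\leq\frac34$ initially, and $v<-1$ where $d<-d_0$. By comparison, $u\geq v$. Thus $u>\frac12$ on $\Omega_t'$, so $u(t)$ has a wall for $t\in[0,T]$. In addition,
\begin{equation}\label{eq:core}
0\leq1-u\leq2\eps^2\quad\text{ on }\Omega_t'\text{ for }t\in[1,T].
\end{equation}

\emph{Step 2: discrepancy.} In this step we use the metric and time rescaled by $\eps^{-2}$. Let $H(u)=W(u)+\eps^{3/2}(2-u^2)$ and $P=\frac12|\nabla u|^2-H(u)$. Bochner's formula gives
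\[
(\partial_t-\Delta)P=-|\nabla^2u|^2+H'W'-2\eps^{3/2}|\nabla u|^2-\Ric(\nabla u,\nabla u),
\]
where $\Ric=O(\eps^2)$. At a positive spatial maximum of $P$ we have $|\nabla^2u|\geq|H'|$. Also $(H')^2\geq H'W'$, because $H'-W'$ and $W'$ have the same sign on $[-1,1]$. Hence $\partial_tP\leq-2\eps^{3/2}P$ at such a point. Parabolic estimates give $P\leq C$ at rescaled time $1$. In the original variables we conclude that
\begin{equation}\label{eq:disc}
\xi(u(t))\leq3\sqrt\eps\quad\text{ for }t\geq1\text{ and small }\eps.
\end{equation}

\emph{Step 3: return.} We claim that there is $T$ such that, for all small $\eps$, every solution as in (ii) satisfies $|u(t)|>\frac34$ on $G_D$ for some $t\in[1,T]$. Together with Step 1, this proves (ii) by iteration.

If the claim fails, then for each $j\in\N$ there are counterexamples with $T=2j$ and arbitrarily small $\eps$. By the energy identity there is $t_j\in[j,2j]$ with $\int\eps\res(u(t_j))^2\leq A/j$. Let $\chi(s)$ increase from $0$ to $1$ inside $\Omega'_{t_j}$, and define $u_j=1-\chi\,(1-u(t_j))$ on $U$. Thus $u_j=1$ below $\Omega'_{t_j}$ and $u_j=u(t_j)$ above it. On $\Omega'_{t_j}$, the estimates \eqref{eq:core} and \eqref{eq:disc} give $\eps|\nabla u|^2\leq7\sqrt\eps$, and therefore
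\[
e(u_j)\leq C_j\sqrt\eps,\qquad \eps\res(u_j)^2\leq2\eps\res(u(t_j))^2+C_j\sqrt\eps .
\]
Choosing $\eps=\eps_j$ small enough, we may apply Lemma~\ref{lem:almost}. The limit is supported in $\{s\geq0\}$, so by Lemma~\ref{lem:gap} it avoids $G_D$. Hence $|u(t_j)|=|u_j|>\frac34$ on $G_D$ for large $j$, a contradiction.
\end{proof}

\paragraph{Descent.}
The following general position statement plays the role of the usual Morse index bound in min-max theory.

\begin{lemma}\label{lem:generic}
Every sweepout can be approximated uniformly in $X$ by sweepouts $f$ such that each $\Phi_t(f(y))$ converges, as $t\to\infty$, to a critical point of index at most $p$.
\end{lemma}

\begin{proof}
Since $W$ is analytic, every orbit with $|u|\leq1$ converges to a critical point \cite{Simon}. The maps $\Phi_t$ are $C^1$, and their differentials have dense range by backward uniqueness for the adjoint equation \cite[\S7.3]{Henry}.

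Let $w$ be a critical point of index greater than $p$. We split $X=X_-\oplus X_+$ into the negative and nonnegative spectral subspaces of its Hessian. In an equivalent Hilbert norm, $D\Phi_1(w)$ strictly expands $X_-$ and does not expand $X_+$. Let $\mathcal T$ be the closed set of points whose forward $\Phi_1$-orbit stays in a small closed ball around $w$. Then $|(v-v')_-|\leq|(v-v')_+|$ for all $v,v'\in\mathcal T$. Indeed, the opposite inequality would persist under iteration and force exponential growth.

Given $n\in\N$ and $v_0\in\Phi_n^{-1}(\mathcal T)$, density of the range provides a $(p+1)$-dimensional subspace $Z$ such that $D\Phi_n(v_0)$ maps $Z\setminus\{0\}$ into the cone $\{|y_-|>2|y_+|\}$. Near $v_0$, the set $\Phi_n^{-1}(\mathcal T)$ is then the graph of a Lipschitz map from a subset of $Z^\perp$ to $Z$. By separability, the points converging to critical points of index greater than $p$ are covered by countably many closed sets $\Gamma$ of this kind.

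We extend the given sweepout to an odd map on $S^p$ and approximate it by an odd $C^1$ map $f$. Consider a cap $\{y_i\geq(p+1)^{-1/2}\}$ and one of the sets $\Gamma$. Those $z\in Z$ for which $y\mapsto f(y)+y_iz$ sends a point of the cap into $\Gamma$ form a Lipschitz image of a subset of $S^p$. This is a null set in $Z$. Hence avoiding $\Gamma$ on the cap is an open and dense condition on odd $C^1$ maps. The caps and their antipodes cover $S^p$, so Baire's theorem concludes the proof.
\end{proof}

\begin{lemma}[Width estimate]\label{lem:width}
Let $0\leq a<A$ and suppose that $\gamma_{\lambda,k}(A)>\gamma_{\lambda,k}(a)+C_0(A+1)$. Then there are an admissible surface $\Sigma\subset(N,g_{\lambda,k})$ and $m\in\N$ with $a\leq m|\Sigma|\leq A$.
\end{lemma}

\begin{proof}
Suppose not. Consider a sequence of critical points with $\eps\to0$, $|u|\leq1$, index at most $p$ and energy in $[a,A]$. By the discussion after Theorem~\ref{thm:reg}, its limit surface is disconnected, or two-sided and nonseparating. By Lemmata~\ref{lem:stable} and~\ref{lem:persist}\,(i) it avoids one of the slabs $G_D$. Hence, for small $\eps$, every critical point with $|u|\leq1$, index at most $p$ and energy at most $A$ lies in the open set
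\[
\mathcal O=\{E_\eps<a\}\cup\bigcup_{D\in\mathcal D}\bigl\{|u|>\tfrac34\text{ on }G_D\bigr\}.
\]
Let $f\colon Y\to X$ be a sweepout with $E_\eps\circ f<A$ and $\gen(Y)\geq\gamma_{\lambda,k}(A)$. By Lemma~\ref{lem:generic} we may assume that the orbit of every $f(y)$ enters $\mathcal O$. By Lemma~\ref{lem:persist}\,(ii), from then on it always has a wall or energy less than $a$. As $Y$ is compact and $\mathcal O$ is open, this holds at a common time $T$.

Let $Y'$ be the zero set of $F\circ\Phi_T\circ f$, with $F$ from Lemma~\ref{lem:wall}. On $Y'$ the sweepout $\Phi_T\circ f$ has no walls, so its energy is less than $a$. By \eqref{eq:BU}, $\gen(Y')\geq\gen(Y)-C_0(A+1)$. This contradicts the hypothesis.
\end{proof}

\section{Existence of one-sided surfaces}\label{sec:proof}

We combine a counting argument in the spirit of \cite{MN} with a conformal perturbation as in \cite{IMN}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
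Suppose that $\mathcal S_0$ is finite, possibly empty. Let $B$ be a small closed ball in the interior of $M$ which is disjoint from all members of $\mathcal S_0$. We choose $\vartheta$ supported in $B$ and equal to $1$ on a smaller ball $B'$. Let $\Lambda=\{m|\hat S|:m\in\N,\ S\in\mathcal S_0\}$. Given a large number $A\notin\Lambda$, we set $p=\lfloor(A/C_1)^3\rfloor$. The elements $\ell_1>\dots>\ell_n$ of $\Lambda$ below $A$ satisfy $n\leq CA$, with $C$ independent of $A$.

\emph{Step 1: between the levels.} Call $S\in\mathcal S_\lambda$ a \emph{limit} if it arises in Lemma~\ref{lem:compact} with $\lambda_k\equiv\lambda$ from surfaces of area at most $A+1$. There is $\lambda_0>0$ such that all limits with $\lambda\leq\lambda_0$ avoid $B$. Otherwise, Lemma~\ref{lem:compact} applied to a diagonal sequence would give a member of $\mathcal S_0$ meeting $B$. Since $g_\lambda=g$ outside $B$, these limits belong to $\mathcal S_0$. We claim that
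\begin{equation}\label{eq:between}
\gamma_\lambda(a')\leq\gamma_\lambda(a)+C_0(A+2)
\quad\text{ if }\lambda\leq\lambda_0,\ \ 0\leq a<a'\leq A,\ \ [a,a']\cap\Lambda=\emptyset .
\end{equation}
The energies for $g_{\lambda,k}$ and $g_\lambda$ differ by a factor at most $t_k$, where $t_k\searrow1$. Hence $\gamma_{\lambda,k}(t_ka')\geq\gamma_\lambda(a')$ and $\gamma_{\lambda,k}(a/t_k)\leq\gamma_\lambda(a)$. If \eqref{eq:between} fails, Lemma~\ref{lem:width} provides admissible surfaces $\Sigma_k$ and integers $m_k$ with $a/t_k\leq m_k|\Sigma_k|\leq t_ka'$. By Lemma~\ref{lem:compact}, these numbers accumulate at an element of $\Lambda\cap[a,a']$, a contradiction.

\emph{Step 2: across a level.} We trivialise $L$ over $B'$. If $\int_{B'}u=0$, $E_\eps(u)\leq2A$ and $\eps$ is small, then $u$ has energy at least $c>0$ in $B'$. This follows from the Modica--Mortola theorem \cite{Modica} and the relative isoperimetric inequality. The two terms of the energy carry the weights $(1+\lambda\vartheta)^{1/2}$ and $(1+\lambda\vartheta)^{3/2}$. Lowering $\lambda$ to $\lambda'$ therefore lowers the energy of such a section by at least $c'(\lambda-\lambda')$. Restricting a sweepout to the zero set of $\int_{B'}u$, we obtain from \eqref{eq:BU} that
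\begin{equation}\label{eq:across}
\gamma_\lambda(a)\leq\gamma_{\lambda'}\bigl(a-c'(\lambda-\lambda')\bigr)+1\quad\text{ for }a\leq A\text{ and }0\leq\lambda'<\lambda\leq1 .
\end{equation}

\emph{Step 3: counting.} Let $\lambda_i=(1-\frac i{n+1})\lambda_0$ and let $\eta>0$ be sufficiently small. We descend from energy $A$ to energy $0$. Estimate \eqref{eq:across} takes us from $\gamma_{\lambda_{i-1}}(\ell_i+\eta)$ to $\gamma_{\lambda_i}(\ell_i-\eta)$, and \eqref{eq:between} applies on the $n+1$ remaining intervals. Since $\gamma_{\lambda_n}(0)=0$, Lemma~\ref{lem:sweep} gives
\[
(A/C_1)^3\leq p+1=\gamma_{\lambda_0}(A)\leq(n+1)\,C_0(A+2)+n\leq C'A^2,
\]
where $C'$ is independent of $A$. This is false for large $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:euclid}]
Properly embedded surfaces in a ball are orientable. A mean convex domain in $\R^3$ has connected boundary. If it is not a ball, this boundary has positive genus and $H^1(M;\Z_2)\neq0$. If the symmetry group of $M$ is finite, Theorem~\ref{thm:main} concludes the proof.

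Otherwise $M$ is a solid torus of revolution disjoint from its axis. For odd $n$ we apply Theorem~\ref{thm:main} to $M/\Z_n$ and lift one of the surfaces to $M$. Every component of the lift is one-sided, because it covers with odd degree. Any two one-sided surfaces in a solid torus intersect, so the lift is connected and $\Z_n$-invariant. Being nonorientable, it is not a surface of revolution, so only finitely many rotations about the axis preserve it. Letting $n\to\infty$ gives infinitely many geometrically distinct surfaces.
\end{proof}

\section{Nonexistence of Möbius bands}\label{sec:non}

In this section $K\subset\R^3$ is a smooth convex body with outer normal $n$ and principal curvatures at least $\kappa>0$. The notation is independent of the previous sections.

\begin{lemma}\label{lem:body}
There is such a body $K$ containing only countably many embedded free boundary minimal surfaces.
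\end{lemma}

\begin{proof}
We follow the proof of the bumpy metrics theorem (cf.~\cite{White17,ACS}), varying the domain instead of the metric. Let $S$ be a free boundary minimal surface in a body near the unit ball. For nearby surfaces and bodies, the mean curvature and the contact angle form a smooth map which is Fredholm of index zero in the surface variable. The cokernel of its linearisation consists of the Jacobi fields satisfying the linearised free boundary condition.

A normal variation of $\partial K$ which vanishes along $\partial S$ can change the contact angle by an arbitrary function. A Jacobi field annihilating all these variations has vanishing Cauchy data, and so it is zero by unique continuation. Hence finitely many smooth variations of $K$ make the linearisation surjective. By Sard's theorem, the bodies admitting a degenerate solution in a small closed neighbourhood of $S$ locally form a closed, nowhere dense set. Countably many neighbourhoods suffice. For a generic smooth body, all solutions are therefore nondegenerate, hence isolated, hence countable in number.
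\end{proof}

We fix distinct points $P,Q\in\partial K$ and write $K_\rho=K\setminus(B_\rho(P)\cup B_\rho(Q))$. The next lemma localises the area bounds of Choi--Wang \cite{CW} and Fraser--Li \cite{FL}. It uses a weighted Reilly identity (cf.~\cite{LX}) with a weight which vanishes before reaching $P$ and $Q$.

\begin{lemma}[Area estimate]\label{lem:area}
Given $b\in\N$ and $\rho>0$ there are $\delta,C>0$ with the following property. If a smooth domain $M\supset K$ coincides with $K$ in a neighbourhood of $K_\delta$, then every connected, embedded free boundary minimal surface $\Sigma\subset M$ with first Betti number at most $b$ satisfies $|\Sigma\cap K_\rho|\leq C$.
\end{lemma}

\begin{proof}
\emph{Step 1: the weight.} For small $\eta>0$ let $P'=P+\eta n(P)$ and $Q'=Q+\eta n(Q)$, and define on $K$
\[
U(x)=\log|x-P'|+\log|x-Q'|+|x|^2+\tfrac34|\log\eta| .
\]
The trace of $\nabla^2U$ over any plane is at least $4$. For $x\in\partial K$ we have
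\[
\langle x-P',n(x)\rangle\leq C|x-P|^2-\eta\langle n(P),n(x)\rangle,
\]
and likewise for $Q'$. Hence $\partial_nU\leq C$ on $\partial K$, and $\partial_nU\leq0$ within distance $c\sqrt\eta$ of $P'$ or $Q'$. Beyond that distance, $U\geq\frac14|\log\eta|-C$.

We fix $\eta$ so small that $\partial_nU\leq\kappa(U-1)_+$, that $U>2$ on $K_\rho$, and that $U(P),U(Q)<0$. Then we choose $\delta$ so that $U<0$ outside $K_\delta$. Given $\Sigma$, let $V=U-c_0$, where $c_0\in(0,1)$ is a regular value of $U$ on $\Sigma\cap K$ and on its boundary. The region $\Omega=K\cap\{V>0\}$ is connected, being $K$ with two nearly round half-balls removed. We may assume that $\Sigma'=\Sigma\cap\Omega$ is nonempty. All constants in Steps 2 and 3 may depend on $\Sigma$, except those in \eqref{eq:hersch}.

\emph{Step 2: an eigenfunction.} Let $\mathcal Lz=-V^{-1}\dv_\Sigma(V^2\nabla z)$. Let $\Lambda_t$ be its second Neumann eigenvalue on $\Sigma'\cap\{V>t\}$, with eigenfunction $z_t$ satisfying $\int Vz_t=0$ and $\sup|z_t|=1$. This surface is orientable with genus at most $b$. If it is disconnected, then $\Lambda_t=0$. Otherwise it has a conformal map to $S^2$ which covers each point at most $b+1$ times. Balancing this map as in \cite{YY} gives
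\begin{equation}\label{eq:hersch}
\Lambda_t\int_{\Sigma'\cap\{V>t\}}V\leq8\pi(b+1)\max_K U_+^2 .
\end{equation}
For small $t_0$, the function $h=2-V/t_0$ satisfies $\mathcal Lh\geq2|\nabla^\Sigma V|^2/t_0>\Lambda_th$ on $\{t<V\leq t_0\}$. Its conormal derivative is nonnegative on $\partial K$ and on $\{V=t\}$. By comparison, $|z_t|\geq\frac12$ somewhere in $\{V\geq t_0\}$. Letting $t\to0$ along a sequence, we obtain a bounded, nonconstant solution of $\mathcal Lz=\Lambda z$ on $\Sigma'$ with $\partial_nz=0$ on $\partial K$, where $\Lambda=\lim\Lambda_t$. In view of \eqref{eq:hersch}, it remains to prove $\Lambda\geq2$.

\emph{Step 3: the Reilly identity.} By exhaustion we find a bounded function $\phi$ on $\Omega$ with $\dv(V^2\nabla\phi)=0$ away from $\Sigma'$, with $\phi=z$ on $\Sigma'$, and with $\partial_n\phi=0$ on $\partial K$. It is smooth on each side of $\Sigma'$ away from the edge $\Sigma'\cap\partial K$. Even reflection across $\partial K$ produces Lipschitz coefficients, a $C^{1,1}$ interface and $C^{1,1}$ data. So on each side $\phi$ is locally in $W^{2,q}$ up to the edge for all $q<\infty$. Estimates on balls of radius $cV$ give $|\nabla z|+|\nabla\phi|\leq C/V$.

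The tensor $B=\nabla^2(V\phi)-\phi\nabla^2V=V\nabla^2\phi+dV\otimes d\phi+d\phi\otimes dV$ is trace-free, and $\dv B=\Delta V\,\nabla\phi-\nabla^2V(\nabla\phi)$. Therefore
\begin{equation}\label{eq:reilly}
\dv\bigl(V^2B(\nabla\phi)\bigr)=V|B|^2+V^2\langle\dv B,\nabla\phi\rangle\geq V|B|^2+4V^2|\nabla\phi|^2 .
\end{equation}
On $\partial K$ we have $B(\nabla\phi,n)\leq(\partial_nV-\kappa V)|\nabla\phi|^2\leq0$. On $\Sigma'$, let $\nu$ be the outer normal of one side and $A$ the corresponding second fundamental form. Minimality gives $B(\nu,\nu)=\mathcal Lz$, and
\[
B(\nabla z,\nu)=V\langle\nabla z,\nabla\phi_\nu\rangle+\phi_\nu\langle\nabla V,\nabla z\rangle-VA(\nabla z,\nabla z)+V_\nu|\nabla z|^2 .
\]
The last two terms cancel when we add the contributions of both sides. If $\psi$ denotes the sum of the two outer normal derivatives of $\phi$, the total boundary term on $\Sigma'$ is thus
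\begin{equation}\label{eq:bdry}
\dv_\Sigma(V^3\psi\nabla z)+2\Lambda V^2\psi z .
\end{equation}
We multiply \eqref{eq:reilly} by $\chi^2$, where $\chi$ is the logarithmic cutoff rising from $0$ at $V=t^2$ to $1$ at $V=t$, and integrate. The edge contributes nothing, because $\phi\in W^{2,q}$ and $\partial_nz=0$. We absorb the term containing $B(\nabla\phi,\nabla\chi)$ into $\int\chi^2V|B|^2$. The remaining errors are bounded by
\[
\int_\Omega V^3|\nabla\chi|^2|\nabla\phi|^2+C\int_{\Sigma'}V^3|\psi||\nabla z||\nabla\chi|\leq\frac{C}{|\log t|}.
\]
Green's formula gives $\int_{\Sigma'}\chi^2V^2\psi z=\int_\Omega\chi^2V^2|\nabla\phi|^2+o(1)$. Letting $t\to0$ and using \eqref{eq:bdry}, we conclude that $4\int_\Omega V^2|\nabla\phi|^2\leq2\Lambda\int_\Omega V^2|\nabla\phi|^2$. Since $\phi$ is nonconstant, $\Lambda\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Let $K$ be as in Lemma~\ref{lem:body}. Countably many curves cannot cover $\partial K$, so we may choose $P\in\partial K$ on no free boundary minimal surface in $K$. Let $Q\in\partial K$ be any other point, and join $P$ to $Q$ by an arc outside $K$. By \cite[Theorem~3.1]{LM}, a one-handle can be attached in an arbitrarily small neighbourhood of this arc while preserving strict mean convexity. This gives strictly mean convex solid tori $M_j\supset K$ which coincide with $K$ near $K_{1/j}$.

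Suppose that every $M_j$ contains a connected, embedded free boundary minimal surface $\Sigma_j$ with first Betti number at most $b$ which meets all meridian discs. By Lemma~\ref{lem:area}, the areas are locally bounded in $K\setminus\{P,Q\}$. By the first variation formula, so are the boundary lengths.

\emph{Step 1: total curvature.} We argue as in Ilmanen's local Gauss--Bonnet estimate \cite{Ilmanen}. Let $f$ be a function on $K$ which equals the sum of the squares of the Fermi coordinates near $P$ and near $Q$, and which is positive elsewhere. Near these two points, $\partial_nf=0$ and $\nabla^2f=2\,\mathrm{Id}+O(\sqrt f)$.

Fix a small $t_0$, let $j$ be large, and let $t\in[t_0,2t_0]$ be a regular value of $f$ on $\Sigma_j$ and on $\partial\Sigma_j$. The curve $\Sigma_j\cap\{f=t\}$ has curvature at most $C(1+|A|)/|\nabla^{\Sigma_j}f|$. Each of its $m$ components has total curvature at least $1$, since it is closed or meets $\partial K$ orthogonally at two nearby points. Moreover, $\Sigma_j\cap K\cap\{f\geq t\}$ has at most $2m$ corners and Euler characteristic at least $1-b-m$. The Gauss--Bonnet theorem yields
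\[
\int_{\Sigma_j\cap K\cap\{f\geq t\}}|A|^2\leq C+C\int_{\Sigma_j\cap\{f=t\}}\frac{1+|A|}{|\nabla^{\Sigma_j}f|}.
\]
We multiply by $2(t-t_0)$ and integrate in $t$. With $\zeta=\min\{(f-t_0)_+,t_0\}$, the coarea formula gives $\int\zeta^2|A|^2\leq C+C\int\zeta(1+|A|)$. Hence the total curvature is locally bounded in $K\setminus\{P,Q\}$.

\emph{Step 2: the limit.} By the local compactness theory of \cite{CS} and \cite[\S\S4--6]{FL}, locally bounded area and total curvature imply that a subsequence converges to a properly embedded free boundary minimal surface $S$ in $K\setminus\{P,Q\}$. The convergence is smooth with finite multiplicity away from a discrete set. Since $S$ is two-sided, its compact parts away from this set embed in $\Sigma_j$. Thus the double of $S$ has finite genus.

Near $P$, the flux $I(t)=\int_{S\cap\{f=t\}}|\nabla^Sf|$ satisfies $tI'\geq(1-C\sqrt t)I$, and $I(t)\geq3|S\cap\{f<t\}|$. Hence $|S\cap\{f<t\}|\leq Ct$. The function $f$ is strictly subharmonic on $S$ with zero conormal derivative, so every component of $S\cap\{f<t\}$ reaches the level $t$. If such a component accumulates at $P$, it has area at least $ct$ by the monotonicity formula. Therefore $S$ has finitely many ends at $P$, and likewise at $Q$. It follows that $S$ has finite topology, and its closure is a smooth, embedded free boundary minimal surface in $K$.

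For small $t$ and large $j$, the component of $\{f=t\}$ near $P$ is a meridian disc of $M_j$. It meets $\Sigma_j$, and hence it meets $S$. Thus $P$ lies in the closure of $S$, contradicting the choice of $P$. So $M=M_j$ has the required property for some $j$. The last assertion of the theorem follows because cutting $M$ along a meridian disc yields a ball.
\end{proof}

\section{Conjectures}

Theorem~\ref{thm:main} gives no information about the topological type or the area of the individual surfaces, and Theorem~\ref{thm:non} shows that the least topological complexity of a nonorientable solution depends on the geometry of $M$. We conjecture that every strictly mean convex solid torus contains nonorientable free boundary minimal surfaces of infinitely many topological types and of arbitrarily large area.

It remains open which solid tori contain Möbius bands. The round toroids of \cite{Schulz} are foliated by free boundary minimal discs, whereas the examples in Section~\ref{sec:non} contain a convex body in which all small meridian discs have been replaced by much larger, unstable ones. We conjecture that every strictly mean convex solid torus foliated by free boundary minimal discs contains infinitely many embedded free boundary minimal Möbius bands.

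\end{document}
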